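# Half-integrality of cuspidal reducibility points and normalization of intertwining operators; the case of all reductive $p$-adic groups

Claude

*Autonomous unpublished manuscript*

Let $F$ be a finite extension of $\mathbb Q_p$ with residue field of order $q$, and let $G$ be a connected reductive group over $F$. We use the same letter for a group and its $F$-points. Fix a parabolic subgroup $P=MN$, its opposite $\bar P=M\bar N$, and a maximal torus $T\subset M$. Let $\Phi$ be the absolute root system and $\mathbb Z\Phi\subset X^*(T)$ the root lattice. An element $\nu$ of $X^*(M)_F\otimes\mathbb C\subset X^*(T)\otimes\mathbb C$ defines an unramified character $\chi_\nu$ of $M$, with $\chi_{s\lambda}=|\lambda|^s$. Induction $i_P^G$ is normalized. We fix an irreducible unitary cuspidal representation $\sigma$ of $M$.

When $P$ is maximal, let $\tilde\alpha\in\mathbb Q\Phi$ be the sum of the fundamental weights attached to the absolute simple roots outside $M$, and put $\sigma_s=\sigma\otimes\chi_{s\tilde\alpha}$. We have the standard intertwining operators
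$$J(\sigma,s):i_P^G\sigma_s\to i_{\bar P}^G\sigma_s,\qquad \bar J(\sigma,s):i_{\bar P}^G\sigma_s\to i_P^G\sigma_s ,$$
whose product $\bar JJ$ is a scalar $j(\sigma,s)$. By Silberger [Si1], $i_P^G\sigma_s$ is reducible for at most one real $s>0$. We call this number $s(\sigma)$, and put $s(\sigma)=0$ if there is none. We ask which values $s(\sigma)$ can take, and whether $J$ can be normalized by $L$-factors of the shape predicted by Langlands.

For generic $\sigma$ and quasi-split $G$, Shahidi [Sh] answered both questions; then $s(\sigma)\in\{0,\frac12,1\}$. For symplectic and orthogonal groups, Mœglin [M1] deduced from a weak global lifting hypothesis that $s(\sigma)$ is a half-integer. She described it by a set of Jordan blocks without gaps and of fixed parity, and obtained the product formula up to an invertible function. Twisted endoscopy has since supplied the lifting ([Ar], [M2]).

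For other groups the question is tied to Lusztig's conjecture [Lu] on the parameters of Hecke algebras. Solleveld [So] proved that conjecture for most simple groups, leaving open the quaternionic hermitian groups and types $E_7$, $E_8$. Ohara [Oh] proved it under tameness hypotheses. I know of no earlier proof that $s(\sigma)$ is even rational in general.

The results below make no assumption on $G$, $p$ or $\sigma$, and use no lifting to a general linear group.

**THEOREM 1.** *Let $P$ be any parabolic subgroup and $\nu\in X^*(M)_F\otimes\mathbb R$. If $i_P^G(\sigma\otimes\chi_\nu)$ has a tempered subquotient, then $2\nu\in\mathbb Z\Phi$.*

Now let $P$ be maximal. For $|u|=1$, choose $y\in i\mathbb R$ with $q^y=u$ and put $s_u=s(\sigma_y)$. This does not depend on $y$, and it vanishes for all but finitely many $u$ (see 4.3).

**THEOREM 2.** (i) *We have $2s(\sigma)\tilde\alpha\in\mathbb Z\Phi$. In particular $s(\sigma)\in\frac12\mathbb Z$, and $s(\sigma)\in\mathbb Z$ if $\tilde\alpha\notin\mathbb Z\Phi$.*

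(ii) *For every $u$, we have $s_{-u}\equiv s_u \pmod{\mathbb Z}$.*

These two statements allow us to define Jordan blocks and local factors for any group. Put
$$\mathrm{Jord}_u=\{2s_u-1,\,2s_u-3,\dots\}\cap\mathbb Z_{>0},$$
$$L_1(s)=\prod_u\prod_{a\in \mathrm{Jord}_u}\bigl(1-uq^{-s-(a-1)/2}\bigr)^{-1},\qquad L_2(s)=\prod_{\{u,-u\},\ s_u\notin\mathbb Z}\bigl(1-u^2q^{-s}\bigr)^{-1},$$
$$r(s)=\frac{L_1(s)\,L_2(2s)}{L_1(1+s)\,L_2(1+2s)} .$$
Both $L_1$ and $L_2$ are $L$-factors of tempered Weil–Deligne representations. Define $r^\vee$ by replacing $u$ with $u^{-1}$ in each Euler factor.

**THEOREM 3.** *There is a constant $c>0$ such that $j(\sigma,s)=c\,r(s)\,r^\vee(-s)$. The operators*
$$R(s)=c^{-1/2}r(s)^{-1}J(\sigma,s),\qquad \bar R(s)=c^{-1/2}r^\vee(-s)^{-1}\bar J(\sigma,s)$$
*satisfy $\bar R(s)R(s)=1$. Moreover $R(s)$ is holomorphic and nonzero for $\mathrm{Re}\,s\ge0$, and unitary for $\mathrm{Re}\,s=0$.*

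It was known that some normalization with these analytic properties exists. What is new is that it always has the form found in [M1] for classical groups. We also obtain the first part of Lusztig's conjecture, as formulated in the introduction of [So].

**COROLLARY.** *For every Bernstein block of every connected reductive group over a non-archimedean local field, the Hecke algebra parameters satisfy $q_\alpha q_{\alpha*}^{\pm1}\in q^{\mathbb Z}$.*

The main step concerns the semisimple parameter $\varphi_\pi$ of Fargues and Scholze [FS]. A *$q$-Weil number* is an algebraic number all of whose conjugates have absolute value $q^{m/2}$, for a single $m\in\mathbb Z$. These numbers form a group.

**THEOREM 4.** *Suppose that the connected centre of $G$ is anisotropic, and let $\pi$ be a discrete series representation. In every algebraic representation of ${}^LG$, the eigenvalues of $\varphi_\pi(\mathrm{Frob})$ are $q$-Weil numbers.*

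Over local function fields of characteristic $p>3$, Gan, Harris and Sawin [GHS] proved a stronger purity statement by global methods. Our proof is local. In §1 we show that only Weil numbers occur on the basic strata of $\mathrm{Bun}_G$, using a theorem of Mieda [Mi]. In §§2–3 we show that, for a discrete series representation, every eigenvalue of Frobenius does occur on a basic stratum. For this we combine the spectral action with the character formula of Hansen, Kaletha and Weinstein [HKW]. Fu [Fu] used that combination earlier to prove stability at elliptic parameters.

The parity statement needs a separate argument, given in §5. It is a fixed-point count in the spirit of the Smith theory of Treumann and Venkatesh [TV]. Section 7 says what remains unproved.

## 1. How to control Frobenius on the basic strata

1.1. *Recollections.* Fix a prime $\ell\ne p$ and identify $\Lambda=\overline{\mathbb Q}_\ell$ with $\mathbb C$. Let $\Gamma$ be the absolute Galois group of $F$. We take ${}^LG=\hat G\rtimes \mathrm{Gal}(E/F)$, where $E$ is a finite Galois extension that splits $G$ and trivializes every class in the finite set $H^1(F,G)$. We use the following results of [FS].

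(a) The category $D_{\rm lis}(\mathrm{Bun}_G,\Lambda)$ is glued from the derived categories of smooth representations of the groups $G_b$, $b\in B(G)$, by functors $i_b^*$ and $i_{b!}$. An object is compact if and only if its stalks $i_b^*y$ are compact and almost all zero [FS, VII.7]. We call it *finite* if, in addition, the stalks have cohomology of finite length. Each connected component of $\mathrm{Bun}_G$ contains exactly one basic stratum, which is open.

(b) Each representation $V$ of ${}^LG$ gives an exact functor $T_V$ with an action of $W_F$. It preserves compact objects and finite objects. It preserves each connected component if $Z(\hat G)^\Gamma$ acts trivially on $V$ [FS, IX.2].

(c) Perfect complexes on $Z^1(W_F,\hat G)/\hat G$ act on compact objects. The vector bundle defined by $V$, with its tautological $W_F$-action, acts by $T_V$ [FS, X.1.3]. For irreducible $\pi$, the ring $\mathcal O(Z^1)^{\hat G}$ acts on $i_{1!}\pi$ through the character corresponding to $\varphi_\pi$.

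(d) The map $\pi\mapsto\varphi_\pi$ is compatible with twists by characters, central characters, normalized parabolic induction, and homomorphisms inducing an isomorphism of adjoint groups [FS, IX.0.5].

*In §§1–3 the connected centre of $G$ is anisotropic.*

Let $E_\infty$ be the completion of $E(\varpi_E^{1/p^\infty})$. Its tilt is the completed perfection of $E_0=\mathbb F_{q_E}((t))$. Fix a geometric Frobenius element $\gamma\in W_{E_\infty}\subset W_F$. Until the end of §3, "Weil number" means $q_E$-Weil number. We say that a $\Lambda[\gamma]$-module is *of Weil type* if it is a union of finite-dimensional submodules on which all eigenvalues of $\gamma$ are Weil numbers. This property passes to subquotients, extensions and filtered colimits.

1.2. *Good diamonds.* Put $C=\mathbb C_p$. For a quasi-compact diamond, compactly supported cohomology with coefficients in $\Lambda$ is obtained by taking the derived limit over the coefficients $\mathbb Z/\ell^n$ and then extending scalars.

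Let $X$ be one of the separated, locally spatial diamonds over $E_\infty$ considered below. We call $X$ *good* if $H^*_c(U_C,\Lambda)$ is finite-dimensional and of Weil type for every quasi-compact $U$ that is separated and étale over $X$. Put $\mathbb T^d=\mathrm{Spd}\,E_\infty\langle x_1^{\pm1/p^\infty},\dots,x_d^{\pm1/p^\infty}\rangle$.

**LEMMA.** (i) *The diamond $\mathbb T^d$ is good.*

(ii) *A diamond covered by good open subsets is good.*

(iii) *If $\tilde X\to X$ is a $\mathbb Z_p(1)^d$-torsor and $\tilde X$ is good, then $X$ is good.*

By tilting, $\mathbb T^d$ is the diamond of the affinoid torus over $E_0$, and the two have the same étale site [Sc, §15]. So any $U$ as above comes from a quasi-compact, separated, smooth rigid space over the local field $E_0$. The main theorem of [Mi] says that the Frobenius eigenvalues on the compactly supported cohomology of such a space are Weil numbers. This proves (i).

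Part (ii) follows from Mayer–Vietoris, applied to a finite cover of $U$ by quasi-compact open subsets.

For (iii), the pull-back $f:\tilde U\to U$ is proper, and is geometrically a torsor under a pro-$p$ group. Averaging splits the map $\mathbb Z/\ell^n\to Rf_*\mathbb Z/\ell^n$, compatibly with $n$ and $\gamma$. Hence $H^*_c(U_C,\Lambda)$ is a direct summand of $H^*_c(\tilde U_C,\Lambda)$. ∎

1.3. *Small Schubert varieties.* Call a dominant cocharacter $\mu$ *small* if it is minuscule (possibly central), or is the coroot of the highest root of a simple factor of $G_E$. Let $\mathrm{Gr}_{\le\mu}$ be the Schubert variety in the $B_{\rm dR}^+$-Grassmannian over $E_\infty$, and $\mathcal S_\mu$ its Satake sheaf.

**LEMMA.** *Let $\mu$ be small, and let $U$ be quasi-compact, separated and étale over $\mathrm{Gr}_{\le\mu}$. Then $H^*_c(U_C,\mathcal S_\mu)\otimes\Lambda$ is of Weil type.*

The open cell $\mathrm{Gr}_\mu$ maps to a flag variety $\mathrm{Fl}=L^+G/\mathcal P$, of dimension $d$ say. In the coordinates $x_i$ of the Weyl translates of the big cell, the affinoids
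$$B=\{|x_i-c_i|=1\ \text{ for all } i\},\qquad c_i\in\{0,1\},$$
cover $\mathrm{Fl}$, as one sees on the special fibre. Extracting $p$-power roots of the $x_i-c_i$ gives a $\mathbb Z_p(1)^d$-torsor $\mathbb T^d\to B$. So $\mathrm{Fl}$ is good by 1.2.

If $\mu$ is minuscule, then $\mathrm{Gr}_{\le\mu}=\mathrm{Fl}$, and $\mathcal S_\mu$ is constant up to a shift and a half-integral Tate twist. This case is finished.

Otherwise $\mathrm{Gr}_{\le\mu}=\mathrm{Gr}_\mu\sqcup\{e\}$. We use the resolution of Ngô and Polo ([NP]; see [Zh] in mixed characteristic). Let $Z$ be the closure of the fibre of $\mathrm{Gr}_\mu\to \mathrm{Fl}$ over the origin. It is the Schubert curve of the affine simple reflection, so it is a projective line, consisting of that fibre and $e$. The map
$$f:\widetilde{\mathrm{Gr}}=L^+G\times^{\mathcal P}Z\longrightarrow \mathrm{Gr}_{\le\mu}$$
is proper. It is an isomorphism over $\mathrm{Gr}_\mu$, and its fibre over $e$ is $\mathrm{Fl}$.

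On $\mathbb T^d$, the element $c_i+[(x_i-c_i)^\flat]$ of $B_{\rm dR}^+$ lifts $x_i$. Therefore $\mathbb T^d\to\mathrm{Fl}$ lifts to $L^+G$, and
$$\widetilde{\mathrm{Gr}}\times_{\mathrm{Fl}}\mathbb T^d\simeq\mathbb T^d\times\mathbb P^1 .$$
This product is covered by open subsets over which $\mathbb T^{d+1}$ is a $\mathbb Z_p(1)$-torsor. So $\widetilde{\mathrm{Gr}}$ is good by 1.2.

Let $\iota$ be the inclusion of $\mathrm{Gr}_\mu$, and $m$ its dimension. We have two triangles
$$\iota_!\mathbb Z_\ell\to Rf_*\mathbb Z_\ell\to e_*R\Gamma(\mathrm{Fl}_C,\mathbb Z_\ell),\qquad \iota_!\mathbb Z_\ell[m](m/2)\to\mathcal S_\mu\to e_*(\mathcal S_\mu)_e ,$$
where $\sqrt q$ has been adjoined to the coefficients. The fibre of $U_C$ over $e$ is a finite set. The first triangle thus shows that $H^*_c(U_C,\iota_!\mathbb Z_\ell)\otimes\Lambda$ is of Weil type for every $U$.

By geometric Satake [FS, VI.11], $\gamma$ acts on $H^i(\mathrm{Gr}_{\le\mu,C},\mathcal S_\mu)$ by $q_E^{i/2}$. The second triangle, with $U=\mathrm{Gr}_{\le\mu}$, then shows that the stalk $(\mathcal S_\mu)_e$ is of Weil type. The same triangle now gives the lemma for every $U$. ∎

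1.4. **PROPOSITION.** *Let $V$ be a representation of ${}^LG$ whose irreducible $\hat G$-constituents have small highest weights. Let $b$ be basic and $\pi$ an irreducible representation of $G$. Then the cohomology of $i_b^*T_Vi_{1!}\pi$ is of Weil type.*

The representation $\pi$ is a compact object. It therefore lies in the thick subcategory generated by the $\text{c-Ind}_K^G\Lambda$, with $K$ open and pro-$p$. So we may replace $\pi$ by $\text{c-Ind}_K^G\Lambda$. Since $\gamma\in W_E$, we may also treat each constituent $V_\mu$ separately.

By [FS, IX.3 and VII.5.2] (see also [HKW, §6.4]), the cohomology in question is then
$$\varinjlim_U H^*_c(U_C,\mathcal S_\mu)\otimes\Lambda ,\tag{1}$$
after possibly replacing $\mu$ by its dual, which is again small. Here $U$ runs through the quasi-compact open subsets of the local shtuka space $\mathrm{Sht}_K$. This space classifies modifications of $\mathcal E_b$ into a geometrically trivial bundle, bounded by $\mu$, with a level $K$ structure.

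We must identify the action of $\gamma$. As the connected centre is anisotropic, the Newton point of $b$ is trivial, so $b$ comes from $H^1(F,G)$. Thus $\mathcal E_b$ is the pull-back of a $G$-torsor over $F$, which is trivial over $E$. It follows that $\mathrm{Sht}_K$ is defined over $E$, and is separated and étale over $\mathrm{Gr}_{\le\mu}$. The Weil group action coming from $\mathrm{Div}^1$ differs from the Galois action for this $E$-structure by a power of the absolute Frobenius, which acts trivially on cohomology.

In (1) we may take the $U$ to be defined over $E$. Lemma 1.3 then applies to each term. ∎

## 2. How to discard the non-basic strata

For a finite object $y$, let $\Theta_y$ be the alternating sum of the characters of the cohomology groups of $i_1^*y$. For a strongly regular elliptic element $g\in G$, put
$$S_g(y)=\sum_{g'}\Theta_y(g'),$$
where $g'$ runs through the conjugacy classes in the stable class of $g$. This function of $y$ is additive on triangles.

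2.1. **LEMMA.** *Let $y$ be a finite object whose basic stalks vanish. Let $e$ be an endomorphism of the exact functor $T_V$ which induces an idempotent on $T_Vy$, with image $y'$. Then $\Theta_{y'}$ vanishes on regular elliptic elements.*

Fix a representation $\pi'$ of $G$ of finite length. For any compact object $x$, the complex $i_1^*T_Vx$ is compact. So the number
$$t(x)=\sum_i(-1)^i\,\mathrm{tr}\bigl(e\mid \mathrm{Ext}^i_G(i_1^*T_Vx,\pi')\bigr)$$
is defined, and it is additive on triangles.

Let $b$ be non-basic and $\tau$ an irreducible representation of $G_b$. The split centre of $G_b$ has positive rank, so there is an unramified surjection $G_b\to\mathbb Z$. The representation $\tilde\tau=\tau\otimes\Lambda[\mathbb Z]$ is finitely generated, hence compact. There is an exact sequence
$$0\to\tilde\tau\to\tilde\tau\to\tau\to0 .$$
Therefore $t(i_{b!}\tau)=t(i_{b!}\tilde\tau)-t(i_{b!}\tilde\tau)=0$. This is the usual deformation argument for Euler–Poincaré pairings, as in [SS, III.4].

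The object $y$ is a successive extension of shifts of such $i_{b!}\tau$. So $t(y)=0$, which says that the Euler–Poincaré pairing of $i_1^*y'$ with $\pi'$ vanishes. By [SS, III.4.21], this pairing is the inner product of the two characters over the elliptic set. Letting $\pi'$ run through the cohomology groups of $i_1^*y'$, we find that $|\Theta_{y'}|^2$ has integral zero over that set. ∎

2.2. **LEMMA.** *If $Z(\hat G)^\Gamma$ acts trivially on $V$, then $S_g(T_Vy)=\dim V\cdot S_g(y)$ for every finite object $y$.*

The cone of $\bigoplus_{b\ \rm basic}i_{b!}i_b^*y\to y$ has zero basic stalks. By 2.1 with $e=1$, it contributes nothing to either side. The basic strata with $b\neq1$ lie in other connected components, so they contribute nothing either. We may thus assume that $y=i_{1!}\tau$, with $\tau$ of finite length.

Let $V_\mu$ be a constituent of $V|_{\hat G}$. The image of $\mu$ in $\pi_1(G)_\Gamma$ is zero. By [HKW, 6.4.5 and 6.5.2], the character of $i_1^*T_{V_\mu^\vee}i_{1*}\tau$ at $g$ is
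$$(-1)^{\langle2\rho,\mu\rangle}\sum_{\lambda\in X_*(T_g)}\dim V_\mu[\lambda]\ \Theta_\tau(g_\lambda).$$
Here $T_g$ is the centralizer of $g$, and $g_\lambda$ is the stable conjugate of $g$ whose invariant is the image of $\lambda$ in $X_*(T_g)_\Gamma=H^1(F,T_g)$. The sign is $+1$, because $\langle 2\rho,\mu\rangle \bmod 2$ depends only on the image of $\mu$ in $\pi_1(G)_\Gamma$.

For each weight $\lambda$, the map $g'\mapsto g'_\lambda$ permutes the conjugacy classes in the stable class. Summing over these classes gives the lemma with $i_{1*}\tau$ in place of $i_{1!}\tau$. Verdier duality exchanges $i_{1!}\tau$ and $i_{1*}\tau^\vee$. It commutes with the Hecke operators up to an involution on $V$ that preserves the dimension and our hypothesis [FS, IX.2.2]. The formula for $i_{1*}\tau^\vee$ at $g^{-1}$ therefore gives the formula for $i_{1!}\tau$ at $g$. ∎

2.3. **LEMMA.** *If $\pi$ is a discrete series representation, then $S_g(i_{1!}\pi)\ne0$ for some $g$.*

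Let $f$ be a pseudo-coefficient of $\pi$ ([Ka], [SS, III.4]). Then $f(1)$ is the formal degree of $\pi$, and the orbital integral of $f$ at a regular elliptic element $g$ is $\overline{\Theta_\pi(g)}$.

Take $g=\exp(a^2X)$, with $X$ regular elliptic in the Lie algebra and $a\in F^\times$ small. By the Shalika germ expansion, this orbital integral is a polynomial in $|a|^{-1}$. Its constant term is $f(1)$ times the germ of the trivial orbit. By Rogawski [Ro], that germ is the same nonzero constant for all regular elliptic $X$. The sum over the stable class is thus a polynomial with nonzero constant term, so it cannot vanish for all small $a$. ∎

## 3. Weights in the simplest case: anisotropic centre

We prove Theorem 4. Put $x=i_{1!}\pi$, and fix $g$ as in 2.3.

3.1. *Vector bundles on the fibre.* Let $\mathfrak m\subset\mathcal O(Z^1)^{\hat G}$ be the maximal ideal of $\varphi_\pi$. Let $\mathcal Y\subset Z^1(W_F,\hat G)$ be the affine scheme that it defines. This scheme is connected, since it contains a unique closed orbit. Write $V_{\mathcal Y}$ for the equivariant vector bundle $V\otimes\mathcal O_{\mathcal Y}$.

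The group $\hat G$ is reductive and we are in characteristic zero. Hence every equivariant vector bundle on $\mathcal Y$ is a direct summand of some $V_{\mathcal Y}$. For the same reason, the morphisms $V_{\mathcal Y}\to V'_{\mathcal Y}$ are the morphisms between the corresponding bundles on $Z^1/\hat G$, taken modulo $\mathfrak m$.

The ideal $\mathfrak m$ kills $x$, and so it kills every $T_Vx$. By 1.1(c), the assignment $V_{\mathcal Y}\mapsto T_Vx$ therefore extends to an additive functor $W\mapsto W*x$, from equivariant vector bundles on $\mathcal Y$ to the homotopy category of finite objects. Explicitly, if $W$ is the image of an idempotent of $V_{\mathcal Y}$, then $W*x$ is the image of the induced idempotent of $T_Vx$. We have $(V_{\mathcal Y}\otimes W)*x=T_V(W*x)$.

Let $\mathcal R$ be the complexified Grothendieck ring of these bundles. Define a linear form $\phi$ on $\mathcal R$ by $\phi([W])=S_g(W*x)$, and put
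$$I=\{r\in\mathcal R:\ \phi(r\mathcal R)=0\}.$$
This is an ideal. It is proper, because $\phi(1)\neq0$. Choose a homomorphism $\theta$ of $\mathbb C$-algebras from $\mathcal R$ to a field, with $\theta(I)=0$. By 2.2,
$$\theta([V_{\mathcal Y}])=\dim V\quad\text{whenever } Z(\hat G)^\Gamma \text{ acts trivially on } V. \tag{2}$$

3.2. **LEMMA.** *Suppose that $Z(\hat G)^\Gamma$ acts trivially on $V$, and let $W$ be a direct summand of $V_{\mathcal Y}$. Then $\theta([W])=\mathrm{rk}\,W$.*

Write $V_{\mathcal Y}=W\oplus W'$, and apply (2) to the exterior powers of $V$. We obtain
$$\Bigl(\sum_i\theta([\wedge^iW])t^i\Bigr)\Bigl(\sum_i\theta([\wedge^iW'])t^i\Bigr)=(1+t)^{\dim V}.$$
The two factors have constant term $1$. Their degrees are at most $\mathrm{rk}\,W$ and $\mathrm{rk}\,W'$, and these ranks add up to $\dim V$. So the first factor equals $(1+t)^{\mathrm{rk}\,W}$. Compare the coefficients of $t$. ∎

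3.3. *Proof of Theorem 4.* Let $\mu$ be small, and let $V$ be an irreducible representation of ${}^LG$ containing $V_\mu$. Its $\hat G$-constituents are Galois conjugates of $V_\mu$, so 1.4 applies to $V$.

The element $\gamma$ acts on $V_{\mathcal Y}$. The coefficients of its characteristic polynomial are invariant functions, hence constant on $\mathcal Y$. This polynomial is therefore that of $\varphi_\pi(\gamma)$ on $V$. For each root $\beta$, the generalized eigenspace $W_\beta$ is a direct summand of $V_{\mathcal Y}$ of positive rank.

Suppose that $\beta$ is not a Weil number. The object $y=W_\beta*x$ is a direct summand of $T_Vx$ on which $\gamma-\beta$ is nilpotent. By 1.4, all its basic stalks vanish.

Let $W$ be any equivariant bundle on $\mathcal Y$, written as the image of an idempotent of some $V'_{\mathcal Y}$. Lift this idempotent to an endomorphism $e$ of the bundle $V'$ on $Z^1/\hat G$. Then $(W\otimes W_\beta)*x$ is the image of $e$ on $T_{V'}y$. By 2.1, $\phi([W][W_\beta])=0$. So $[W_\beta]\in I$, and
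$$\theta([W_\beta\otimes V^\vee_{\mathcal Y}])=0 .$$
On the other hand, $Z(\hat G)^\Gamma$ is central in ${}^LG$, so it acts trivially on $V\otimes V^\vee$. By 3.2, the left side equals $\mathrm{rk}\,W_\beta\cdot\dim V$, which is not zero. This contradiction shows that $\beta$ is a Weil number.

The weights of the $V_\mu$ with $\mu$ small generate $X^*(\hat T)$. Indeed, the short coroots generate the coroot lattice, and each class modulo that lattice contains a minuscule element. So the eigenvalues of $\varphi_\pi(\gamma)$ are $q_E$-Weil numbers in every representation.

Finally, $\varphi_\pi$ is semisimple, so inertia has finite image. If $q_E=q^f$, it follows that $\varphi_\pi(\mathrm{Frob})^{fk}=\varphi_\pi(\gamma)^k$ for some $k\geq1$. The eigenvalues of $\varphi_\pi(\mathrm{Frob})$ are therefore $q$-Weil numbers. ∎

## 4. The general case

From now on $G$ is arbitrary.

4.1. Let $\pi$ be irreducible. Choose $w\in W_E$ with $|w|\neq1$, and conjugate $\varphi_\pi(w)$ to an element $t\in\hat T$. Define $h_\pi\in X^*(T)\otimes\mathbb R$ by
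$$|\lambda(t)|=|w|^{\langle h_\pi,\lambda\rangle/2}\qquad\bigl(\lambda\in X_*(T)=X^*(\hat T)\bigr).$$
The Weyl orbit of $h_\pi$ does not depend on the choices.

**PROPOSITION.** *If $\pi$ is a unitary discrete series representation, then $h_\pi\in\mathbb Z\Phi$.*

The central character of $\pi$ is unitary, so $h_\pi\in\mathbb R\Phi$ by 1.1(d). The pull-back of $\pi$ to the simply connected cover $G_{\rm sc}$ of the derived group is a finite sum of discrete series representations [Si2]. Let $\pi_{\rm sc}$ be one of them.

Choose an anisotropic maximal torus $S$ of $G_{\rm sc}$, and put
$$G^+=(G_{\rm sc}\times S)/Z(G_{\rm sc}).$$
The centre of $G^+$ is $S$, which is connected and anisotropic. The subgroup $G_{\rm sc}(F)S(F)$ has finite index in $G^+(F)$. Extend the central character of $\pi_{\rm sc}$ to $S(F)$, induce, and take an irreducible summand. This gives a discrete series representation $\pi^+$ of $G^+$ whose restriction contains $\pi_{\rm sc}$.

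By 1.1(d), the elements $h_\pi$ and $h_{\pi^+}$ of $\mathbb R\Phi$ both agree with $h_{\pi_{\rm sc}}$, up to the Weyl group. By Theorem 4, $h_{\pi^+}$ is a character of a maximal torus $T^+$ of $G^+$. As it lies in $\mathbb R\Phi$, it is trivial on the connected centre $S$. So it belongs to $X^*(T^+/S)=\mathbb Z\Phi$. ∎

4.2. *Proof of Theorems 1 and 2(i).* Let $\pi$ be an irreducible tempered subquotient of $i_P^G(\sigma\otimes\chi_\nu)$. It is a summand of a representation induced from a unitary discrete series representation of a Levi subgroup. So $h_\pi\in\mathbb Z\Phi$, by 4.1 and 1.1(d). Applying 4.1 to $M$ gives $h_\sigma\in\mathbb Z\Phi$.

By 1.1(d) again, $h_\pi$ is Weyl conjugate to $h_\sigma+2\nu$, up to a sign in front of $\nu$ fixed by the normalization of class field theory. The lattice $\mathbb Z\Phi$ is stable under the Weyl group, so $2\nu\in\mathbb Z\Phi$. This proves Theorem 1.

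Now let $P$ be maximal and $s=s(\sigma)>0$. By [Ca, §7.1], $i_P^G\sigma_s$ has a square-integrable subquotient, and the normalizer of $M$ contains an element $w$ with $w\tilde\alpha=-\tilde\alpha$. Theorem 1 gives $2s\tilde\alpha\in\mathbb Z\Phi$. Pairing with a simple coroot outside $M$ gives $2s\in\mathbb Z$.

Moreover $2\tilde\alpha=\tilde\alpha-w\tilde\alpha$ lies in $\mathbb Z\Phi$. So if $\tilde\alpha\notin\mathbb Z\Phi$, the integer $2s$ must be even. ∎

4.3. *The function $j$.* Let $P$ be maximal. We recall Silberger's formula [Si1] in the form given in [So, §1].

Either $j$ is constant on the unramified twists of $\sigma$, and then all the $s_u$ vanish. Or, after a unitary unramified twist, we have $w\sigma\simeq\sigma$ and
$$j(\sigma\otimes\chi)=c'\,\frac{(A-Y)(B+Y)}{4-Y^2},\qquad Y=X+X^{-1},\quad A=q_\alpha+q_\alpha^{-1},\quad B=q_{\alpha*}+q_{\alpha*}^{-1}. \tag{3}$$
Here $c'>0$, $q_\alpha>1$, $q_{\alpha*}\ge1$, and $X=\chi(h_\alpha)$.

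The element $h_\alpha$ is defined as follows. Let $G^1$ and $M^1$ be the subgroups generated by the compact subgroups. Consider the elements of $M\cap G^1$ killed by every unramified $\chi$ with $\sigma\otimes\chi\simeq\sigma$. They form an infinite cyclic group modulo $M^1$, and $h_\alpha$ is the generator with $\chi_{\tilde\alpha}(h_\alpha)=q^t$, $t>0$.

Away from $|X|=1$, the reducibility points are exactly the zeros of $j$. Thus, for a unitary twist $\sigma'$ of $\sigma$,
$$q^{t\,s(\sigma')}=\begin{cases}q_\alpha&\text{if } X(\sigma')=1,\\ q_{\alpha*}&\text{if } X(\sigma')=-1,\\ 1&\text{otherwise.}\end{cases}\tag{4}$$
By Theorem 2(i), $2s(\sigma')\tilde\alpha$ lies in $X^*(T)\cap(X^*(M)_F\otimes\mathbb Q)=X^*(M)_F$. Evaluating this rational character at $h_\alpha$ gives
$$q_\alpha,\ q_{\alpha*}\in q^{\frac12\mathbb Z}. \tag{5}$$

Finally, suppose that $q^y=1$. The weight $\tilde\alpha$ is a rational character of the preimage of $M$ in $G_{\rm sc}$, so $\chi_{y\tilde\alpha}$ is trivial on the image of that preimage. It therefore extends to a character of $G$. Twisting by a character of $G$ changes neither $j$ nor reducibility. Hence $s_u$ is well defined, and $j(\sigma,s)$ is a rational function of $q^{-s}$. By (4), $s_u=0$ for all but finitely many $u$.

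## 5. The parity condition

5.1. *The operators as formal series.* Let $\omega\in X^*(M)_F$ be a positive multiple of $\det(\mathrm{Ad}|_{\mathrm{Lie}\,N})$. Put $v=\mathrm{val}\circ\omega$, and let $z$ be an indeterminate. We choose Haar measures on $N$ and $\bar N$ for which compact open subgroups have volume in $p^{\mathbb Z}$.

Let $f$ be a function in $i_P^G(\sigma\otimes z^v)$ with values in $\sigma[z^{\pm1}]$. The Iwasawa projection $\bar N\to M\xrightarrow{v}\mathbb Z$ is proper and bounded below [Wa, II.3]. So each coefficient of $\bar n\mapsto f(\bar ng)$ has compact support, and
$$Jf(g)=\int_{\bar N}f(\bar ng)\,d\bar n$$
is a Laurent series in $z$. It is the expansion of a rational function [Wa, IV.1.1]. The same holds for $\bar J$, with $N$ and $z^{-1}$ in place of $\bar N$ and $z$.

5.2. Let $\ell$ now be a prime dividing $q-1$, and let $\ell^a$ be the largest power of $\ell$ dividing $q-1$. Identify $\mathbb C$ with $\overline{\mathbb Q}_\ell$, and let $\|\cdot\|$ be the Gauss norm on $\mathbb C(z)$. In the next lemma $\sigma$ is irreducible and cuspidal, but need not be unitary.

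**LEMMA.** *Suppose that $\sigma$ has an $M$-stable free $\overline{\mathbb Z}_\ell$-lattice $\mathcal L$. Then there is $c_0\in p^{\mathbb Z}$ such that $\|j(\sigma\otimes z^v)-c_0\|\le|\ell^a|_\ell$.*

We argue by induction on $\dim G$. Let $\lambda$ generate the cocharacter group of the split centre of the image of $M$ in $G_{\rm ad}$. Put $\Delta=\lambda(\mu_{\ell^a})$ and $\Delta_0=\lambda(\mu_\ell)$. These cyclic groups act on $G$. They fix $M$ pointwise and normalize $N$ and $\bar N$.

Let $H$ be the identity component of the fixed points of $\Delta_0$. Its roots are the $\beta$ with $\ell\mid\langle\beta,\lambda\rangle$. Since $\lambda$ is primitive, $H\ne G$. Put $N_H=N^{\Delta_0}$ and $\bar N_H=\bar N^{\Delta_0}$. Either $H=M$, in which case we put $j^H=1$, or $P_H=MN_H$ is a maximal parabolic subgroup of $H$. It suffices to prove that
$$\|j^G(\sigma\otimes z^v)-j^H(\sigma'\otimes z^v)\|\le|\ell^a|_\ell,\qquad \sigma'=\sigma\otimes(\delta_P/\delta_{P_H})^{1/2}, \tag{6}$$
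for one choice of measures. Indeed $\mathcal L$ is also a lattice for $\sigma'$, and changing the measures multiplies $j$ by a power of $p$.

Fix a $\Delta$-stable compact open subgroup $U_0$ of $\bar N$, and give $U_0$ and $U_0\cap H$ volume $1$. Do the same in $N$. We need two facts about locally constant, compactly supported functions $\psi$ with values in $\mathcal L$.

(α) If $\Delta_0\subset\Delta'\subset\Delta$ and $\psi$ is $\Delta'$-invariant on $\bar N$, then $\int_{\bar N}\psi\equiv\int_{\bar N_H}\psi$ modulo $|\Delta'|\mathcal L$. The same holds on $N$.

(β) Suppose that $\psi$ is $\Delta$-invariant on $N_H$, and that $\psi(n)\in|\Delta_n|\mathcal L$ for all $n$, where $\Delta_n$ is the stabilizer of $n$. Then $\int_{N_H}\psi\in\ell^a\mathcal L$.

To prove them, choose a small $\Delta$-stable open subgroup $U$ under which $\psi$ is right invariant. Since $U$ is pro-$p$, a coset of $U$ that is stable under a subgroup of $\Delta$ contains a point fixed by that subgroup. Summing over the $\Delta$-orbits of cosets gives (β).

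For (α), the same remark shows that $(\bar N/U)^{\Delta_0}=\bar N_H/(U\cap H)$. The group $\Delta$ acts freely on all other cosets. Applied to $U_0/U$, this gives $[U_0:U]\equiv[U_0\cap H:U\cap H]\pmod{\ell^a}$. Applied to the sum of the values of $\psi$, it gives (α).

Now take a basis vector $\xi$ of $\mathcal L$. Let $f\in i_P^G(\sigma\otimes z^v)$ be supported on $PU_0$ and equal to $\xi$ on $U_0$. It is $\Delta$-invariant, has values in $\mathcal L[z^{\pm1}]$, and its restriction to $H$ lies in $i_{P_H}^H(\sigma'\otimes z^v)$. Choose a polynomial $D(z)$ with $\|D\|=1$ that clears the denominators of both $J^Gf$ and $J^H(f|_H)$. Then
$$f_1=D\,J^Gf,\qquad f_2=D\,J^H(f|_H)$$
are $\Delta$-invariant and have values in $\mathcal L[z^{\pm1}]$.

For $n\in N_H$, the function $\bar n\mapsto f(\bar nn)$ is $\Delta_n$-invariant. So (α) gives $f_1(n)\equiv f_2(n)$ modulo $|\Delta_n|$. Applying (α) and then (β) to each coefficient, we obtain
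$$D\,j^G\,\xi=\int_Nf_1\equiv\int_{N_H}f_1\equiv\int_{N_H}f_2=D\,j^H\,\xi\pmod{\ell^a}$$
as series in $z^{-1}$. Multiplying by a common denominator of Gauss norm $1$ gives (6). ∎

5.3. **PROPOSITION.** *In formula (3), $q_\alpha q_{\alpha*}\in q^{\mathbb Z}$.*

Up to finite index, the split centre of $M$ is the product of that of $G$ and a torus on which $w$ acts by inversion. Since $w\sigma\simeq\sigma$, we may twist by an unramified character of $G$ and assume that $\sigma$ has central character of finite order. In the variable $z$ we have $Y=z^e+z^{-e}$, where $e=v(h_\alpha)\ne0$.

*Suppose that $q=q_0^2$ is a square.* By (5), $q_\alpha=q_0^k$ and $q_{\alpha*}=q_0^{k'}$ for integers $k,k'$. For each prime $\ell$ dividing $q-1$, the representation $\sigma$ has a lattice [Vi, II.4.12]. Since $\|4-Y^2\|=1$, Lemma 5.2 gives
$$\|c'(A-Y)(B+Y)-c_0(4-Y^2)\|\le|\ell^a|_\ell .$$
The coefficient of $z^{2e}$ shows that $c'$ is an $\ell$-adic unit. The coefficient of $z^e$ then shows that $A\equiv B\pmod{\ell^a}$. Hence $A\equiv B\pmod{q-1}$ in $\mathbb Z[1/p]$.

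Modulo $q-1$, the number $q_0^k+q_0^{-k}$ is congruent to $2$ for even $k$, and to $2q_0$ for odd $k$. If $k$ and $k'$ had different parities, then $q_0^2-1$ would divide $2(q_0-1)$. This is impossible, so $k+k'$ is even.

*Suppose that $q$ is not a square.* Choose $\tau\in\mathrm{Aut}(\mathbb C)$ with $\tau(\sqrt q)=-\sqrt q$. By 5.1, applying $\tau$ to the coefficients of $j(\sigma\otimes z^v)$ gives $j(\sigma''\otimes z^v)$, where
$$\sigma''={}^\tau\sigma\otimes\tau(\delta_P^{1/2})\,\delta_P^{-1/2}.$$
This representation is cuspidal with central character of finite order, hence unitary. It has the same element $h_\alpha$ as $\sigma$.

Formula (3) for the twists of $\sigma''$ therefore holds in a coordinate $\zeta X$, with some $A'',B''\geq2$ in place of $A,B$. Comparing poles gives $\zeta=\pm1$. Comparing the products of the two roots of the numerators, as polynomials in $Y$, gives $\tau(AB)=A''B''>0$. By (5), $\tau$ multiplies $AB$ and $q_\alpha q_{\alpha*}$ by the same sign. So $\tau$ fixes $q_\alpha q_{\alpha*}$, which is therefore an integral power of $q$. ∎

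5.4. *Proof of Theorem 2(ii).* If $j$ is constant, or if $\tilde\alpha\notin\mathbb Z\Phi$, all the $s_u$ are integers. Otherwise $\tilde\alpha$ is a rational character of $M$, so $t$ is an integer. Replacing $u$ by $-u$ multiplies $X$ by $(-1)^t$.

If $t$ is even, (4) gives $s_{-u}=s_u$. If $t$ is odd, (4) and 5.3 give $t(s_u+s_{-u})\in\mathbb Z$. Since $s_u$ and $s_{-u}$ lie in $\frac12\mathbb Z$, they are congruent modulo $\mathbb Z$. ∎

## 6. Normalizing the intertwining operators

6.1. *Proof of Theorem 3.* The contribution of $u$ to $L_1(s)/L_1(1+s)$ telescopes to
$$\frac{1-uq^{-s-s_u}}{1-uq^{-s}}\quad\text{if } s_u\in\mathbb Z,\qquad\qquad \frac{1-uq^{-s-s_u}}{1-uq^{-s-1/2}}\quad\text{if } s_u\in\tfrac12+\mathbb Z .$$
By Theorem 2 these are the only two cases, and the second set of $u$ is stable under $u\mapsto-u$. Therefore
$$\frac{L_2(2s)}{L_2(1+2s)}=\prod_{s_u\notin\mathbb Z}\frac{1-uq^{-s-1/2}}{1-uq^{-s}},\qquad\text{and so}\qquad r(s)=\prod_u\frac{1-uq^{-s-s_u}}{1-uq^{-s}} .$$

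By 4.3, $j(\sigma,s)$ is a rational function of $q^{-s}$, finite and nonzero at $0$ and $\infty$. It has a double pole at each $y\in i\mathbb R$ with $s(\sigma_y)>0$, and simple zeros at the points $y\pm s(\sigma_y)$. It has no other zeros or poles. The function $r(s)r^\vee(-s)$ has the same divisor, so the quotient is a constant $c$. Both functions are positive on the imaginary axis, so $c>0$. The identity $\bar RR=1$ follows.

For $\mathrm{Re}\,s>0$, the operator $J(\sigma,s)$ is holomorphic and nonzero [Wa, IV.1–IV.2], and $r$ has neither zeros nor poles. For $\mathrm{Re}\,s=0$, the operator $\bar J$ is the adjoint of $J$, and $r^\vee(-s)=\overline{r(s)}$. So $R(s)$ is unitary wherever it is defined on the imaginary axis. Its matrix coefficients are then bounded on that axis, so it has no poles there. ∎

6.2. *Proof of the Corollary.* The parameters attached to a root $\alpha$ of a Bernstein block are those of formula (3) for the pair $M\subset M_\alpha$, which has corank one [So, §1]. Over a $p$-adic field, the assertion follows from (5) and 5.3. Over a local function field, [So, Corollary 4.5] gives a block with the same parameters over a close $p$-adic field, which has the same residue field. ∎

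One has $q_{\alpha*}=1$ except for the short roots in a component of type $B_n$ [So, §1]. For all other roots, $q_\alpha$ is therefore itself an integral power of $q$.

## 7. Relation to the Langlands correspondence

Three stronger statements are not proved here.

First, Langlands' conjecture predicts that $j(\sigma,s)^{-1}$ is a product of $\gamma$-factors of $\varphi_\sigma$ acting on the Lie algebras of the dual unipotent radicals. Our factors $L_1$ and $L_2$ have the predicted shape, but they are defined from the reducibility points. We have not expressed them in terms of $\varphi_\sigma$, as [M1] does for classical groups by means of the lift.

Second, Proposition 4.1 shows that the weights of $\varphi_\pi$ are given by a cocharacter of the simply connected cover of the derived group of $\hat G$. It does not produce the homomorphism from $\mathrm{SL}_2$ that would make $\varphi_\pi$ come from a tempered parameter.

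Third, the other part of Lusztig's conjecture restricts the ratios of the parameters attached to roots of different lengths. We do not address it.
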